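# Manin's conjecture for varieties with a dense orbit of a solvable group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over a number field, on which a split connected solvable group acts with a dense orbit and connected generic stabilizer. We prove the Batyrev–Manin asymptotic formula for $X$, for every big line bundle, for rational points and for klt Campana points. For rational points and the anticanonical height, we obtain Peyre's constant and equidistribution. The proof uses a measure rigidity theorem on the unrestricted product $\prod_v G(F_v)$ in place of the spectral expansion of the height zeta function.

## 1. Introduction

### 1.1. Results

Let $F$ be a number field. Let $G=U\rtimes T$ be a split connected solvable group over $F$, so that $U$ is unipotent and $T\cong\mathbb G_m^r$. Let $X$ be a smooth projective geometrically integral variety of positive dimension with a right $G$-action. Assume that $X$ has a dense orbit $Y=H\backslash G$, with $H$ connected.

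Let $D_\beta$ ($\beta\in\overline{\mathcal A}$) be the irreducible components of the divisor $X\setminus Y$. Choose integers $m_\beta\ge1$ such that
$$\Delta=\sum_\beta(1-1/m_\beta)D_\beta$$
has strict normal crossings support. Nothing is assumed about the components with $m_\beta=1$.

As in [PSTV], fix a good integral model outside a finite set of places $S_0$. A point of $Y(F)$ is a *Campana point* if, at every $v\notin S_0$, its intersection multiplicity with each $D_\beta$ is $0$ or at least $m_\beta$. If $\Delta=0$, every point of $Y(F)$ is a Campana point.

Let $L$ be an adelically metrized big line bundle, with height $\mathrm{Ht}_L$. Let $a$ be the least real number for which $aL+K_X+\Delta$ is pseudo-effective. Let $b$ be the codimension of the minimal face of the pseudo-effective cone containing this class.

**Theorem 1.1.** *Suppose that $Y(F)$ contains a Campana point. Then there is $c>0$ such that*
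$$\#\{y\in Y(F)\text{ Campana}:\mathrm{Ht}_L(y)\le B\}\sim c\,B^a(\log B)^{b-1}.$$

**Theorem 1.2.** *If $\Delta=0$ and $L=-K_X$, then $c$ is Peyre's constant, and the points of $Y(F)$ of bounded height equidistribute in $X(\mathbb A_F)$ for the Tamagawa measure.*

These prove the conjectures of [FMT], [BM] and [Pe1] for this class of varieties, and the asymptotic shape predicted in [PSTV, Conjecture 1.1]. The exceptional set is the boundary.

### 1.2. Previous results and new cases

Manin's conjecture was known for:

- flag varieties [FMT], toric varieties [BT], and toric bundles over flag varieties [StT];
- equivariant compactifications of vector groups [CLT] and *bi-equivariant* compactifications of unipotent groups [ShT];
- wonderful compactifications of adjoint groups [STT, GMO] and certain other wonderful varieties [GO];
- a class of spherical Fano varieties of semisimple rank one over $\mathbb Q$ [BBDG].

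For one-sided actions of noncommutative solvable groups, the strongest result I know is Wang's [Wa], which builds on Tanimoto–Tschinkel [TT]. It treats sufficiently split compactifications of the two-dimensional $ax+b$ group over $\mathbb Q$.

For Campana points, the known equivariant cases were vector groups [PSTV], bi-equivariant compactifications of the Heisenberg group [Xi], toric varieties [PS, SS] and wonderful compactifications [CLTT].

Theorems 1.1 and 1.2 apply, over every number field, to the following classes. To my knowledge, none was known in general, even for rational points.

1. All one-sided equivariant compactifications of split connected solvable groups.
2. All equivariant compactifications of homogeneous spaces of unipotent groups. These include all Bott–Samelson varieties of split groups. Theorem 1.1 also counts rational points on Schubert varieties, through these resolutions.
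3. All smooth projective spherical varieties of split reductive groups whose weight lattice is saturated in the character lattice of a Borel subgroup. Saturation is equivalent to connectedness of the generic Borel stabilizer. Examples are all smooth projective bi-equivariant compactifications of split reductive groups, and all smooth projective embeddings of $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$ and $\mathrm{GL}_{p+q}/(\mathrm{GL}_p\times \mathrm{GL}_q)$.

The method gives no error term, and I do not treat non-split tori or disconnected stabilizers. The constant proposed in [PSTV] has since been revised [Sh, CLTT]. I identify $c$ with a conjectural constant only in Theorem 1.2.

### 1.3. Method

We prescribe the heights of a point with respect to all boundary divisors, as suggested by Peyre [Pe2], and take a weak limit of the counting measures. The average of this limit over $U(F)\backslash U(\mathbb A_F)$ is easy to compute. It corresponds to the main term isolated in [TT].

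We then remove the average, one copy of $\mathbb G_a$ at a time. A failure at any stage gives a non-uniform equivariant family of measures on $\mathbb A_F/F$. Theorem 3.1 shows that such a family can only come from a nonconstant regular function on $Y$ whose values are almost integral at most places. A pole of the function along the boundary excludes this.

The induction is in the spirit of Furstenberg's work on skew products [Fu]. The use of independent small primes goes back to Hooley [Ho].

### 1.4. Conventions and inputs

Write $\mathbb A=\mathbb A_F$. Let $\psi=\prod\psi_v$ be Tate's character of $\mathbb A/F$, and use self-dual additive measures. The residue field at a finite place $v$ has $q_v$ elements. We say that $v$ has *degree one* if $F_v=\mathbb Q_p$.

For unipotent $U$, the quotient $U(F)\backslash U(\mathbb A)$ is compact of volume $1$, and $U(F)U(F_v)$ is dense in $U(\mathbb A)$ for every $v$. The characters of $U(\mathbb A)$ trivial on $U(F)$ are the $\psi\circ\ell$, for $F$-homomorphisms $\ell:U\to\mathbb G_a$.

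We use ideal counting, the theorems of Mertens, Chebotarev and Lang–Weil, and the following results.

**(W)** (Weyl; [GT, Lemma 4.4].) Let $g(n)=cn^D+\cdots$ be a real polynomial with $|\sum_{n\le N}e^{2\pi ig(n)}|\ge\delta N$. Then $\|qc\|_{\mathbb R/\mathbb Z}\ll_{\delta,D}N^{-D}$ for some positive integer $q\ll_{\delta,D}1$.

**(H)** (Hua; [Va, Theorem 7.1].) If $g\in\mathbb Q_p[z]$ has degree at most $D$ and a nonconstant coefficient outside $\mathbb Z_p$, then $\int_{\mathbb Z_p}\psi_p(g(z))\,dz\ll_Dp^{-1/(2D)}$.

**(E)** (Lagarias–Neshveyev [LN].) For a number field $K$, multiplication by $K^\times$ is ergodic on $\mathbb A_K$ with additive Haar measure.

## 2. Equivariant measures on $\mathbb A/F$

Scalars and translations act on measures by push-forward. We write $\hat\rho(\lambda)=\int\psi(\lambda\xi)\,d\rho(\xi)$ for $\lambda\in F$. Equivariance identities are required to hold almost everywhere for each group element.

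**Proposition 2.1.** *Let $K/F$ be finite, let $k\ge1$, and put $Q=N_{K/F}^k$. Let $(\rho_x)_{x\in\mathbb A_K}$ be a measurable family of probability measures on $\mathbb A/F$ with $\rho_{ax}=Q(a)\rho_x$ for $a\in K^\times$. If $\rho_x$ is not almost everywhere Haar measure, then $\rho_x(Q(x)\mathbb A+F)>0$ on a set of positive measure.*

*Proof.* After scaling $\rho$ by an element of $F^\times$, the function $f(x)=\hat\rho_x(1)$ is not almost everywhere zero. Choose $\mathcal B=\mathcal B_\infty\times\mathcal B_f\subset\mathbb A_K$ with $\int_{\mathcal B}f\ne0$, where $\mathcal B_\infty$ is a convex body and $\mathcal B_f$ is a coset of a compact open subgroup.

For a large integer $P$, let $x^{(P)}$ be obtained from $x$ by putting $1$ at all finite places of norm greater than $P$. It is an idele for almost every $x$. Set
$$\mathcal B(P)=\{x\in\mathcal B:P^{-1/2}\le|x^{(P)}|\le P^{-1/3}\},\qquad \Lambda_P(x)=\{a\in K^\times:ax^{(P)}\in\mathcal B\}.$$

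We first show that, with $\gamma$ denoting Euler's constant,
$$\int_{\mathcal B(P)}f\longrightarrow\frac{e^{-\gamma}}6\int_{\mathcal B}f.\tag{2.1}$$
Condition on the coordinates $x_S$ in a large finite set $S$. The probability that $x^{(P)}$ generates a given ideal $\mathfrak a$ outside $S$, with all prime factors of norm at most $P$, is
$$N\mathfrak a^{-1}\prod_{\mathfrak p\notin S,\ N\mathfrak p\le P}(1-N\mathfrak p^{-1}).$$
Sum over $P^{1/3}\le N\mathfrak a/|x_S|\le P^{1/2}$. For large $P$ the condition on prime factors is automatic, and the sum tends to $e^{-\gamma}/6$ by ideal counting and Mertens' theorem. This proves (2.1) for functions of finitely many coordinates. The general case follows by $L^1$-approximation.

If $x\in\mathcal B(P)$ and $a\in\Lambda_P(x)$, then the part of $(a)$ supported on primes of norm greater than $P$ is integral of norm $O(P^{1/2})$. It is therefore trivial. Consequently the sets $\Lambda_P(x)x$ are the classes of a finite measure-preserving equivalence relation on $\mathcal B(P)$. Thus
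$$\int_{\mathcal B(P)}f=\int_{\mathcal B(P)}\int\mathop{\mathbb E}_{a\in\Lambda_P(x)}\psi(Q(a)\xi)\,d\rho_x(\xi)\,dx.$$
By (2.1) and Fatou's lemma, there are $\delta>0$ and a set of $x$ of positive measure for which, for infinitely many $P$, we have $x\in\mathcal B(P)$ and
$$\rho_x(\Xi_P)\ge\delta,\qquad \Xi_P=\Big\{\xi:\Big|\mathop{\mathbb E}_{a\in\Lambda_P(x)}\psi(Q(a)\xi)\Big|\ge\delta\Big\}.$$
Fix such an $x$. We claim that, for these $P$,
$$\Xi_P\subset Q(x^{(P)})\mathcal K+F\tag{2.2}$$
with $\mathcal K\subset\mathbb A$ compact and independent of $P$.

Write $x^{(P)}=a_0z/R$. Here $a_0\in K^\times$, the idele $z$ lies in a fixed compact set, and the large real number $R$ acts at the archimedean places. Put $a'=aa_0$ and $\xi'=\xi/Q(a_0)$.

For a fixed integer $M$, the element $a'$ ranges over the nonzero points of a union of cosets of $M\mathcal O_K$ in $M^{-1}\mathcal O_K$ that lie in a convex set of diameter $O(R)$. There are $\asymp R^{[K:\mathbb Q]}$ such points.

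Put $D=k[K:F]$, and represent $\xi'$ by $(\xi_\infty,\xi_f)$ with $\xi_f\in M^D\widehat{\mathcal O}_F$. Then $\psi(Q(a')\xi')=\psi_\infty(Q(a')\xi_\infty)$. The $D$-th powers span $F$ over $\mathbb Q$, so we can choose $e_j\in M\mathcal O_F$ whose $D$-th powers form a basis.

Suppose $\xi\in\Xi_P$. Split the sum over $a'$ into $O(R^{[K:\mathbb Q]-1})$ progressions with difference $e_j$, each of length $O(R)$. One of them contributes $\gg R$. By (W),
$$\|q\operatorname{Tr}(e_j^D\xi_\infty)\|_{\mathbb R/\mathbb Z}\ll R^{-D}\quad\text{for all }j,$$
with $q\ll1$. So $\xi_\infty$ is within $O(R^{-D})$ of a fixed lattice in $F$. Hence $\xi'\in R^{-D}\mathcal K_1+F$ for a fixed compact set $\mathcal K_1$. This gives (2.2), because $Q(a_0)R^{-D}=Q(x^{(P)})Q(z)^{-1}$.

Enlarge $\mathcal K$ to have the form $\mathcal K_\infty\times M_1^{-1}\widehat{\mathcal O}_F$. For large $P$, the compact sets $Q(x^{(P)})\mathcal K$ decrease to $Q(x)\mathcal K$. Therefore $\rho_x(Q(x)\mathcal K+F)\ge\delta$. ∎

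## 3. The rigidity theorem

In this section only, $E=\prod_\alpha F_\alpha$ is a finite product of finite extensions of $F$, the torus is $T=\operatorname{Res}_{E/F}\mathbb G_m$, and $G=U\rtimes T$.

Assume that $U$ has a filtration $U=U_0\supset U_1\supset\cdots\supset1$ by normal subgroups of $G$, with $U_i/U_{i+1}\cong\mathbb G_a$. Assume that conjugation acts on this quotient by
$$\chi_i(x)=\prod_\alpha N_{F_\alpha/F}(x_\alpha)^{k_{i\alpha}},$$
and that **each $\chi_i$ is trivial or has a negative exponent.**

Let $\Omega=\prod_vG(F_v)$ be the unrestricted product. Write its elements as $y=ux$. Equip it with a product probability measure $\prod P_v$ satisfying the following conditions.

**(P1)** Each $P_v$ is equivalent to Haar measure. For almost all $v$, it is right $G(\mathcal O_v)$-invariant.

**(P2)** The law of $x$ is equivalent to additive Haar measure on $\mathbb A_E$.

**(P3)** Let $\ell:U\to\mathbb G_a$ be a nonzero homomorphism with $\ell(xux^{-1})=\chi(x)\ell(u)$ for a character $\chi$. Then, for all choices of $b_v\in F_v$,
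$$\sum_{v\text{ of degree one}}\left(1-\mathbb E\left|\mathbb E\left[\psi_v\!\left(\frac{\ell(u_v)+b_v}{\chi(x_v)}\right)\,\middle|\,x_v\mathcal O_{E,v}\right]\right|\right)=\infty.$$

The group $G(\mathbb A)$ acts on $\Omega$ on the right. The group $\mathcal L=\bigoplus_vG(F_v)$ acts on the left. These actions commute and preserve null sets. The induced actions of $G(\mathbb A)$, and of finite products of the $G(F_v)$, on measurable functions are continuous for convergence in measure.

**Theorem 3.1.**

(a) *The right action of $G(F)$ on $\Omega$ is ergodic.*

(b) *Let $(\pi_y)_{y\in\Omega}$ be a measurable family of probability measures on $\mathbb A/F$. Suppose that, for some $i$,*
$$\pi_{yu}=\pi_y+\bar u\quad(u\in U_i(\mathbb A)),\qquad \pi_{y\gamma}=\chi_i(\gamma)^{-1}\pi_y\quad(\gamma\in G(F)),\tag{3.1}$$
*where $\bar u\in\mathbb A$ is the image of $u$ modulo $U_{i+1}$. Then $\pi_y$ is almost everywhere Haar measure.*

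We use two facts about independent random variables.

**(A)** A function invariant under $U_i(\mathbb A)$ descends to $\prod_v(G/U_i)(F_v)$. This is Kolmogorov's zero–one law, applied conditionally on the image of $y$.

**(B)** Let $f:\Omega\to S^1$ and $e_v:G(F_v)\to S^1$ be measurable, for $v$ in some set of places. If each $f(y)/e_v(y_v)$ does not depend on $y_v$, then $\sum_v(1-|\mathbb Ee_v|)<\infty$. Indeed, any conditional expectation of $f$ on finitely many coordinates is bounded in modulus by the product of the $|\mathbb Ee_v|$ over the other places. Divergence would force $f=0$.

*Proof of Theorem 3.1.* We induct on $\dim U$. The case $U=1$ is (E). Otherwise, let $Z\cong\mathbb G_a$ be the last nontrivial $U_i$, and let $\chi$ be its character. The hypotheses pass to $G/Z$. By (A) and induction, it suffices to prove (b) for $Z$, and we may use:

$(*)$ *Every measurable function on $\Omega$ invariant under $Z(\mathbb A)$ and $G(F)$ is constant.*

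Part (a) follows from (b). Given an invariant function $0\le f\le1$, apply (b) to the measures with densities
$$\xi\longmapsto1+f(y\xi^{-1})-\int_{Z(\mathbb A)/Z(F)}f(yz)\,dz.$$
It follows that $f$ is $Z(\mathbb A)$-invariant, and hence constant.

Suppose now that $\pi$ satisfies (3.1) for $Z$ and is not almost everywhere Haar measure.

### The case $\chi=1$

Choose $\lambda\ne0$ for which $f(y)=\hat\pi_y(\lambda)$ is not zero. By $(*)$, its modulus is constant, so we may normalize it to be $1$. Applying $(*)$ to $f(gy)\overline{f(y)}$ gives
$$f(gy)=\kappa(g)f(y)\qquad(g\in\mathcal L)$$
for a character $\kappa$, continuous on each $G(F_v)$. Thus $f(y)/\kappa(y_v)$ does not depend on $y_v$, and also $f(yg)=\kappa(g)f(y)$.

By continuity of the right action, $\kappa$ extends to a continuous character of $G(\mathbb A)$ trivial on $G(F)$. Its restriction to $U(\mathbb A)$ is $\psi\circ\ell$. The homomorphism $\ell$ is $T$-invariant and is nonzero on $Z$. Moreover, $\kappa$ is trivial on $T(\mathcal O_v)$ for almost all $v$. Now (B) contradicts (P3).

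### The case $\chi\ne1$

Choose $\alpha$ whose exponent in $\chi$ is $-k<0$. Put
$$Q=N_{F_\alpha/F}^k,\qquad\mathcal G_y=Q(x_\alpha)\mathbb A.$$
Almost surely, $Q(x_\alpha)$ is not an idele, by (P2) and Borel–Cantelli. Hence $\mathcal G_y\cap F=0$, and we regard $\mathcal G_y$ also as an $F$-subspace of $\mathbb A/F$. It is unchanged when $y$ is translated by $G(\mathbb A)$ or $\mathcal L$.

Call a family $\rho$ *homogeneous* if $\rho_{y\gamma}=\chi(\gamma)^{-1}\rho_y$ for $\gamma\in G(F)$. Its average
$$\bar\rho_y=\int_{U(\mathbb A)/U(F)}\rho_{yu}\,du$$
is homogeneous, and depends only on $x$ by (A). Fixing the coordinates of $x$ other than $x_\alpha$ and applying Proposition 2.1, we obtain:

$(**)$ *If $\rho$ is homogeneous and $\bar\rho$ is not almost everywhere Haar measure, then $\rho_y(\mathcal G_y)>0$ with positive probability.*

We will replace $\pi$ by successively simpler families satisfying (3.1). A check over a measure denotes its image under negation.

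**Step 1: a single coset.** The family $\pi_y*\check\pi_y$ is homogeneous. Its Fourier coefficients are $|\hat\pi_y|^2$, so its average is not Haar measure. By $(**)$, with positive probability $\pi_y$ gives positive mass to a coset of $\mathcal G_y$.

By $(*)$, the largest mass of a coset is constant, and so is the finite number of cosets attaining it. Draw one point independently from each of these cosets, according to the normalized restrictions of $\pi_y$. Replace $\pi_y$ by the law of their mean, which makes sense because $\mathbb A/F$ is a $\mathbb Q$-vector space. The new family satisfies (3.1) and is carried by a single coset $\sigma(y)$ of $\mathcal G_y$.

**Step 2: a product of balls.** Choose $\xi\in\sigma(y)$ and use it to identify $\sigma(y)$ with $\mathcal G_y\subset\mathbb A$. Project $\pi_y$ to $F_v$, and intersect all closed balls of mass greater than $2/3$. Any three of these balls meet. Their intersection is therefore nonempty and compact, by Helly's theorem in the archimedean case.

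For finite $v$, this intersection is a ball or a point; call it $\mathsf B_v(y)$. For archimedean $v$, let $\mathsf B_v(y)$ consist of its circumcentre. For almost all $v$, the set $Q(x_\alpha)_v\mathcal O_v$ has mass greater than $2/3$, so it contains $\mathsf B_v(y)$. Thus $\xi+\prod_v\mathsf B_v(y)$ is a compact subset of $\sigma(y)$. It does not depend on $\xi$.

Replace $\pi_y$ by the uniform measure on this set. By $(*)$, the radius of $\chi(x_v)\mathsf B_v(y)$ is constant. So $\pi_y$ is now uniform on a coset of $\chi(x)^{-1}\prod_vC_v$. Here each $C_v$ is zero or a fixed fractional ideal, and $C_v=0$ for archimedean $v$.

For every $g\in\mathcal L$,
$$|\hat\pi_y(1)|=|\hat\pi_{gy}(1)|=1\quad\text{with positive probability.}\tag{3.2}$$
Indeed, for some finite set $S$ containing the support of $g$, there is positive probability that $\chi(x_v)^{-1}C_v\subset\mathcal O_v$ for all $v\notin S$. We may independently require $|\chi(x_v)|_v$ to be large for all $v\in S$.

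**Step 3: left invariance of the coset.** By $(*)$, for each $g\in\mathcal L$ the event $\sigma(gy)=\sigma(y)$ has probability $0$ or $1$. Those $g$ for which it has probability $1$ form a subgroup $\mathcal L_0$.

The homogeneous family $\rho^g_y=\pi_{gy}*\check\pi_y$ is carried by $\sigma(gy)-\sigma(y)$. By $(**)$, we have $g\in\mathcal L_0$ whenever $\bar\rho^g$ is not Haar measure. The Fourier coefficient of $\bar\rho^g$ at $1$ is nonzero for $g=1$, and depends continuously in $L^1(\Omega)$ on $g\in G(F_\infty)$. So $\mathcal L_0$ contains a neighbourhood of $1$ in $G(F_\infty)$, and hence the identity component $G_\infty$.

For $g\in G_\infty$, the measures $\pi_{gy}$ and $\pi_y$ are uniform on cosets of the same group. The difference of these cosets lifts uniquely to $\mathcal G_y$. By $(*)$,
$$\pi_{gy}=\pi_y+\kappa(g)/\chi(x),\qquad\kappa(g)\in\prod_vF_v/C_v,$$
with $\kappa(g)$ independent of $y$. Composition gives
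$$\kappa(gg')=\kappa(g)\chi(g')^{-1}+\kappa(g').\tag{3.3}$$
For finite $v$, the $v$-component of $\kappa$ is a measurable homomorphism from a connected group to a totally disconnected group. It is therefore zero.

For $u\in U(F_\infty)$, we have $yu=(y_\infty uy_\infty^{-1})y$. It follows that $\pi_{yu}$ is a translate of $\pi_y$ by an amount depending only on $u$ and $y_\infty$. Hence, if $g\in G(F_v)$ with $v$ finite, the family $\rho^g$ is right $U(F_\infty)$-invariant. It is also $U(F)$-invariant, so it is $U(\mathbb A)$-invariant by strong approximation. Thus $\bar\rho^g=\rho^g$, which is not Haar measure by (3.2). We have proved that
$$\mathcal L_0\supset\mathcal L^+:=G_\infty\times\bigoplus_{v<\infty}G(F_v).$$

**Step 4: a point mass.** Fix a finite place $v$ and $s\in T(F_v)$ with $|\chi(s)|_v>1$. By Step 3, all the balls $\mathsf B_v(s^jy)$ can be formed using the same origin $\xi$. By $(*)$, the diameter of
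$$\chi(x_v)\big(\mathsf B_v(y)\cup\mathsf B_v(sy)\big)$$
is constant. Applying this at $s^jy$ shows that the diameter of $\mathsf B_v(s^jy)\cup\mathsf B_v(s^{j+1}y)$ decreases geometrically. The balls therefore converge to a point $c_v(y)$.

By $(*)$ again, $\chi(x_v)(\mathsf B_v(y)-c_v(y))$ is a fixed set. Choose an element $a_v$ of it, and select the point $c_v(y)+a_v/\chi(x_v)$ of $\mathsf B_v(y)$. Doing this for every finite $v$ gives a measurable map $c:\Omega\to\mathbb A/F$ with
$$c(y)\in\sigma(y),\qquad c(yz)=c(y)+z,\qquad c(y\gamma)=\chi(\gamma)^{-1}c(y)$$
for $z\in Z(\mathbb A)$ and $\gamma\in G(F)$.

**Step 5: identifying $c$.** For $g\in\mathcal L^+$, lift $c(gy)-c(y)$ to $\mathcal G_y$. By $(*)$, it equals $\kappa(g)/\chi(x)$ for a new map $\kappa:\mathcal L^+\to\prod_wF_w$ satisfying (3.3).

Let $g\in G(F_v)$, with $v$ finite, and let $w\ne v$. Choose $g'\in\mathcal L^+$ supported at $w$ with $\chi(g')\ne1$. Since $g$ and $g'$ commute, (3.3) gives $\kappa(g)_w=0$. Thus $\kappa$ maps $G(F_v)$ to $F_v$. Another application of (3.3) shows that
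$$c(y)-\kappa(y_v)\quad\text{does not depend on }y_v.\tag{3.4}$$

In particular, $c(yu)=c(y)+\kappa(u)$ for $u\in U(F_v)$. The function $\psi\circ c$ is also $U(F)$-invariant. By strong approximation it is an eigenfunction of $U(\mathbb A)$, with eigencharacter $\psi\circ\ell$. Here $\ell$ is nonzero on $Z$.

Let $v$ have degree one. Then $\kappa-\ell$ is a homomorphism from the divisible group $U(\mathbb Q_p)$ to $\ker\psi_v=\mathbb Z_p$, so it vanishes. Equation (3.3) now gives $\ell(xux^{-1})=\chi(x)\ell(u)$. Since $T$ is commutative and $\chi\ne1$, it also gives $\kappa(x)=b_v(\chi(x)^{-1}-1)$ on $T(F_v)$, for some $b_v\in F_v$. Therefore
$$\kappa(ux)=\frac{\ell(u)+b_v}{\chi(x)}-b_v.$$
By (3.4), fact (B) applies to $\psi\circ c$ with $e_v=\psi_v\circ\kappa$. This contradicts (P3). ∎

## 4. Simple points

We return to $G=U\rtimes T$ with $T$ split. The image of $H$ in $T$ is a subtorus. Replacing $T$ by a complementary subtorus preserves transitivity on $Y$, so **we assume $H\subset U$ from now on.**

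Then $Y=(H\backslash U)\times T$, with coordinates $y=(u,t)$. The first factor is an affine space. Hence $Y$ is affine, $\operatorname{Pic}Y=0$, and the units on $Y$ are constants times characters of $T$. The form $\omega=du\,d^\times t$ is $G$-invariant.

In §§4–6, $X$ is any smooth $G$-variety with dense orbit $Y$, **not necessarily proper**. Its boundary is assumed nonempty, with components $D_\alpha$ and integers $m_\alpha\ge1$, for $\alpha\in\mathcal A$. Put $n=\dim X$.

Let $N$ be the cocharacter lattice of $T$. Define $\mathbf n_\alpha\in N$ and numbers $d_\alpha,\lambda_\alpha$ by
$$\langle\chi,\mathbf n_\alpha\rangle=\operatorname{ord}_{D_\alpha}\chi(t),\qquad-\operatorname{div}\omega=\sum d_\alpha D_\alpha,\qquad\lambda_\alpha=d_\alpha-1+1/m_\alpha.$$
For $h\in\mathbb R^{\mathcal A}$, write $\mathbf n(h)=\sum h_\alpha\mathbf n_\alpha$ and $\lambda(h)=\sum\lambda_\alpha h_\alpha$. Set
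$$V=\ker\mathbf n,\qquad V_+=V\cap\mathbb R^{\mathcal A}_{\ge0}.$$

**Lemma 4.1.** *There is a character $\chi_0$ with $d_\alpha+\langle\chi_0,\mathbf n_\alpha\rangle\ge1$ for all $\alpha$. In particular, $\lambda>0$ on $V_+\setminus\{0\}$.*

*Proof.* The $n$-fold wedges of the vector fields of the action span a nonzero finite-dimensional $G$-submodule of $H^0(X,-K_X)$. They vanish along the boundary, since the vector fields are tangent to it. A $G$-eigenvector in this module has no zero on $Y$, so it is a constant multiple of $\chi_0\omega^{-1}$ for some $\chi_0$. ∎

### 4.1. Local pieces and their weights

Let $F_\alpha$ be the field of constants of $D_\alpha$, and put $E=\prod F_\alpha$. Let $S$ be a finite set of places, containing the archimedean and ramified ones. We take $S$ so large that all the data have good reduction outside $S$, and that $F$ and all $F_\alpha$ have $S$-class number one.

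Let $v\notin S$. Primes $\mathfrak p$ of $F_\alpha$ above $v$ with $N\mathfrak p=q_v$ correspond to the geometrically irreducible components of $D_\alpha$ over the residue field. For such a prime, let $A_{\mathfrak p}\subset X(\mathcal O_v)$ consist of the points that

- reduce to a smooth point of the boundary lying on this component, and
- have intersection multiplicity exactly $m_\alpha$ with it.

The *pieces* at $v$ are $Y(\mathcal O_v)$ and the sets $A_{\mathfrak p}$. They are compact open $G(\mathcal O_v)$-stable subsets of $Y(F_v)$. A point is *simple at $v$* if it lies in a piece, and *$S$-simple* if it is simple at every $v\notin S$.

An $S$-simple point $y\in Y(\mathbb A)$ determines an ideal $\mathfrak a=(\mathfrak a_\alpha)$ of $\mathcal O_{E,S}$: the product of the primes indexing its pieces. Put
$$h(y)=h(\mathfrak a)=(m_\alpha\log N\mathfrak a_\alpha)_\alpha,\qquad W(y)=e^{-\lambda(h(y))}=\prod_{v\notin S}W_v(y_v).$$
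Thus $W_v=1$ on $Y(\mathcal O_v)$, and $W_v=q_v^{-m_\alpha\lambda_\alpha}$ on $A_{\mathfrak p}$.

On $A_{\mathfrak p}$, the coordinate $t$ has valuation $m_\alpha\mathbf n_\alpha$. Let $w(\mathfrak p)$ be the integral of $W_v\,du$ over the fibre of $A_{\mathfrak p}$ above any such $t$. It is independent of $t$, by $T(\mathcal O_v)$-invariance. Computing in residue discs and applying Lang–Weil gives
$$w(\mathfrak p)=(1-q_v^{-1})^{-r}\int_{A_{\mathfrak p}}W_v|\omega|_v=q_v^{-1}+O(q_v^{-3/2}),\tag{4.1}$$
because $m_\alpha(d_\alpha-1-\lambda_\alpha)=-1$. The corresponding integral for $Y(\mathcal O_v)$ is $1$.

Extend $w$ multiplicatively to products of such primes lying above distinct places. Put $w=0$ on all other ideals. By (4.1),
$$w(\mathfrak a)N\mathfrak a=\sum_{\mathfrak d\mid\mathfrak a}g(\mathfrak d),\qquad\sum_{\mathfrak d}\frac{|g(\mathfrak d)|}{N\mathfrak d}<\infty,\tag{4.2}$$
since the factor at $v$ of the last sum is $1+O(q_v^{-3/2})$. Ideal counting now gives, uniformly over unit cubes $\mathcal C\subset\mathbb R^{\mathcal A}$,
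$$\sum_{h(\mathfrak a)\in\mathcal C}w(\mathfrak a)\ll1.\tag{4.3}$$

Write $\theta\to\infty$ to mean $\min_\alpha\theta_\alpha\to\infty$. By (4.2) and dominated convergence, we also have the vague limit
$$\sum_{\mathfrak a}w(\mathfrak a)\,\delta_{h(\mathfrak a)-\theta}\longrightarrow\frac{C_S}{\prod m_\alpha}\,\mathrm{Leb}\qquad(\theta\to\infty),\tag{4.4}$$
where
$$C_S=\prod_\alpha\operatorname*{Res}_{s=1}\zeta^S_{F_\alpha}(s)\prod_{v\notin S}\Big[\Big(1+\sum_{\mathfrak p\mid v}w(\mathfrak p)\Big)\prod_{\mathfrak p\mid v}(1-N\mathfrak p^{-1})\Big]>0.$$

### 4.2. Poles produce oscillation

**Lemma 4.2.** *Assume $H^0(X,\mathcal O_X)=F$. Let $\ell:U\to\mathbb G_a$ be a nonzero homomorphism of $T$-weight $\chi$ that vanishes on $H$. Put $\varphi_b=(\ell(u)+b)/\chi(t)$.*

*Let $v$ lie above a prime $p$ that splits completely in all $F_\alpha$. For each $b\in F_v$, one can choose a piece at $v$ so that the values of $\psi_v(\varphi_b)$ on this piece equidistribute on $S^1$ as $p\to\infty$, uniformly in $b$. Here each piece carries the normalized measure $|\omega|_v$.*

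*Proof.* We show that the mean of $\psi_v(j\varphi_b)$ on a suitable piece tends to zero, uniformly for $0<j<p$.

If $\chi=1$, we may take $b=0$. If $\chi\ne1$ and $b\notin\mathbb Z_p$, take the piece $Y(\mathbb Z_p)$. There $\varphi_b\equiv b/\chi(t)$ modulo $\mathbb Z_p$, and $\chi(t)^{-1}$ is distributed as a fixed positive power of a uniform unit. So (H) applies.

It remains to treat $b\in\mathbb Z_p$. Consider the span of $\varphi_0$ and $\chi^{-1}$, omitting $\chi^{-1}$ if $\chi=1$. No nonzero element of this span over $\bar F$ is constant, so each has a pole on $X_{\bar F}$. This says that the linear map taking polar parts is injective. It remains injective modulo all large primes.

The reduction of $\varphi_b$ therefore has a pole along the component indexed by some $\mathfrak p\mid v$. These functions have bounded degree. So the leading polar coefficient is nonzero at all but a proportion $O(1/p)$ of the $\mathbb F_p$-points of that component.

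On a residue disc above one of the remaining points, choose coordinates $(z,z')$, with $z=0$ defining the boundary. Then
$$\varphi_b\equiv\sum_{i=1}^Da_i(z')z^{-i}\pmod{\mathbb Z_p},$$
where $D$ is bounded, all $a_i(z')$ are integral, and at least one is a unit. On $A_{\mathfrak p}$, we have $z=p^{m_\alpha}/\zeta$ with $\zeta$ a uniform unit independent of $z'$. Apply (H) to the resulting polynomial in $\zeta$. Restricting from $\mathbb Z_p$ to its units costs $O(1/p)$. ∎

## 5. Equidistribution of simple points

Throughout this section, assume $H^0(X,\mathcal O_X)=F$. Every nontrivial character of $T$ then has a pole, so the $\mathbf n_\alpha$ positively span $N_{\mathbb R}$. In particular, $V$ contains a vector with all coordinates positive.

Put $\tilde T=\operatorname{Res}_{E/F}\mathbb G_m$, and define a surjective homomorphism
$$\Pi:\tilde T\to T,\qquad\Pi(x)=\prod_\alpha\mathbf n_\alpha(N_{F_\alpha/F}x_\alpha)^{m_\alpha}.$$
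Taking scalar $x_\alpha$ shows that, for a fixed $e\ge1$, its image contains all $e$-th powers, both on $F_v$-points and on $\mathcal O_v$-points.

Set $\tilde G=U\rtimes\tilde T$ and $\tilde Y=H\backslash\tilde G$. A point of $\tilde Y$ is a pair $(y,x)$ with $t(y)=\Pi(x)$. Since $G$ is split solvable, $U$ has a filtration by normal subgroups $U_i$ of $G$ with quotients $\mathbb G_a$. Positive spanning shows that $\tilde G$ satisfies the exponent hypothesis of §3.

For $v\notin S$, let $\Omega_v\subset\tilde Y(F_v)$ consist of the pairs in which $y$ is simple and $x$ generates the ideal of its piece. Let $\nu_v$ be the probability measure on $\Omega_v$ proportional to $W_v\,du\,d^\times x$. Put
$$\mathfrak X=\tilde Y(F_S)\times\prod_{v\notin S}\Omega_v,\qquad G^+=\tilde G(F_S)\times\prod_{v\notin S}\tilde G(\mathcal O_v).$$
The group $G^+$ acts on the locally compact space $\mathfrak X$. Strong approximation for $U$ and the choice of $S$ give $\tilde G(\mathbb A)=\tilde G(F)G^+$.

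For $\theta\in V$, let $z_\theta\in\tilde T(F_\infty)$ have as its $\alpha$-component the positive scalar $\exp(\theta_\alpha/(m_\alpha[F_\alpha:\mathbb Q]))$. Then $\Pi(z_\theta)=1$, so $z_\theta$ is central. Define
$$\mu_\theta=\sum_{\tilde y\in\tilde Y(F)\cap\mathfrak X}W(\tilde y)\,\delta_{\tilde yz_\theta^{-1}}.$$

Choose bounded fundamental domains $\mathfrak F_i\subset G^+$ for $U_i(F)\backslash U_i(\mathbb A)$. For a measure $\mu$ on $\mathfrak X$, put $\mu^{(i)}=\int_{\mathfrak F_i}\mu\cdot u\,du$.

**Proposition 5.1.** *The measures $\mu_\theta$ are locally bounded, uniformly in $\theta\in V$. As $\theta\to\infty$, both $\mu_\theta$ and $\mu_\theta^{(0)}$ converge vaguely to the same positive multiple $\nu$ of $(du\,d^\times x)_S\times\prod\nu_v$.*

*Proof.* **The full average.** By unfolding, $\mu_\theta^{(0)}$ is obtained by summing over $x\in E^\times$ and integrating over $u\in(H\backslash U)(\mathbb A)$.

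Take a test function $\Phi$ depending only on a finite set of places $S'\supset S$. Then
$$\mu_\theta^{(0)}(\Phi)=\sum_{x\in\mathcal O_{E,S'}\cap E^\times}w(x\mathcal O_{E,S'})\,\bar\Phi(xz_\theta^{-1}),$$
where $\bar\Phi\in C_c(E_{S'}^\times)$ is the fibre integral of $\Phi\prod_{v\in S'\setminus S}W_v$. Each ideal has boundedly many generators contributing to this sum. It is therefore uniformly bounded, by (4.3). Since $\mu_\theta(C)\le\mu_\theta^{(0)}(C\overline{\mathfrak F}_0)$ for compact $C$, the first assertion follows.

Now insert (4.2). For each $\mathfrak d$, the additive lattices $\mathfrak dz_\theta^{-1}$ equidistribute in $E_{S'}$. The term indexed by $\mathfrak d$ is $O(|g(\mathfrak d)|/N\mathfrak d)$, by ideal counting. Hence the sum tends to a positive multiple of $\int\bar\Phi\,d^\times x$. This proves $\mu_\theta^{(0)}\to\nu$.

**The probability space.** For $v\notin S$, lift $\nu_v$ to a right $\tilde G(\mathcal O_v)$-invariant probability measure on $\tilde G(F_v)$, by choosing orbit representatives. Convolve it on the left with the image under $\exp$ of the uniform measure on $\varpi_v^{-1}\operatorname{Lie}H(\mathcal O_v)$, where $\varpi_v$ is a uniformizer. The result $P_v^0$ still lifts $\nu_v$.

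Put $P_v=(1-q_v^{-2})P_v^0+q_v^{-2}P_v^1$, where $P_v^1$ is any right $\tilde G(\mathcal O_v)$-invariant probability measure equivalent to Haar measure. For $v\in S$, take any probability measure equivalent to Haar measure. Then (P1) holds.

By (4.1), the law of $x_v$ is within total variation $O(q_v^{-3/2})$ of Haar probability measure on $\mathcal O_{E,v}$. These errors are summable, so (P2) follows from Kakutani's criterion.

In checking (P3), we may replace $P_v$ by $P_v^0$. There are two cases.

- If $\ell$ is nonzero on $H$, the left convolution makes the conditional expectation vanish when $x_v$ is a unit, for almost all $v$. So the sum diverges.
- If $\ell$ vanishes on $H$, use the piece supplied by Lemma 4.2. Its ideal occurs with probability $\gg1/p$. Conditionally on that ideal, $y$ is uniform on the part of the piece where $t$ lies in a fixed coset of $\Pi(\mathcal O_{E,v}^\times)$. This part has relative measure $\gg1$, because that subgroup has bounded index in $T(\mathcal O_v)$. By Lemma 4.2, for large $p$ the conditional expectation has modulus at most $1-\delta$, with $\delta>0$ fixed. The sum diverges by Chebotarev's theorem.

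Thus Theorem 3.1 applies to $\Omega=\prod_v\tilde G(F_v)$.

**Removing the average.** Let $\mu$ be a vague limit of $\mu_\theta$ along a sequence $\theta\to\infty$. We know that $\mu^{(0)}=\nu$. It suffices to show that $\mu^{(i)}=\nu$ implies $\mu^{(i+1)}=\nu$.

On $\mathfrak X\times\mathbb A/F$, consider
$$J=\int_{\mathfrak F_i}(\mu\cdot u)\otimes\delta_{\bar u}\,du.$$
Its first marginal is $\nu$, so it disintegrates as $J=\int\delta_{\tilde y}\otimes\pi_{\tilde y}\,d\nu(\tilde y)$.

The measure $J$ is the limit of the restrictions to $\mathfrak X\times\mathbb A/F$, weighted by $W$, of the measures
$$\int_{U_i(F)\backslash U_i(\mathbb A)}\ \sum_{\tilde y\in\tilde Y(F)}\delta_{(\tilde yuz_\theta^{-1},\,\bar u)}\,du.$$
These are invariant under $U_i(\mathbb A)\tilde G(F)$, acting by
$$(\tilde y,\xi)u=(\tilde yu,\xi+\bar u),\qquad(\tilde y,\xi)\gamma=(\tilde y\gamma,\chi_i(\gamma)^{-1}\xi).$$

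For a fixed element $g$ of this group, the ratio $W(\tilde yg)/W(\tilde y)$ involves only finitely many places. It defines a positive locally constant function on the open set $\mathfrak X\cap\mathfrak Xg^{-1}$. Passing to the limit, $J$ transforms under $g$ on this set with a Radon–Nikodym factor independent of $\xi$. Hence $\pi$ is equivariant under $g$ almost everywhere on this set.

Pull $\pi$ back to the preimage $\mathfrak X'\subset\Omega$ of $\mathfrak X$. This respects null sets, because $\prod P_v$ is a countable mixture of products in which almost every factor is $P_v^0$. Almost every point of $\Omega$ has a $\tilde G(F)$-translate in $\mathfrak X'$, by Borel–Cantelli and the equality $\tilde G(\mathbb A)=\tilde G(F)G^+$. So $\pi$ extends to a family on $\Omega$ satisfying (3.1).

Theorem 3.1 gives $J=\nu\otimes\mathrm{Haar}$. On the other hand, the conditional measures of $J$ over the second factor are translates of $\mu^{(i+1)}$ by elements of $G^+$. Since $\nu$ is $G^+$-invariant, $\mu^{(i+1)}=\nu$. ∎

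We now descend to $Y$. On $Y(F_S)\times\mathbb R^{\mathcal A}$, put
$$M_\theta=\sum_{y\in Y(F)\ S\text{-simple}}W(y)\,\delta_{(y,\,h(y)-\theta)}.$$
Define $\log|t|_S\in N_{\mathbb R}$ by $\langle\chi,\log|t|_S\rangle=\sum_{v\in S}\log|\chi(t)|_v$. By the product formula, $M_\theta$ is supported on
$$\mathbf n(h)=\log|t|_S.\tag{5.1}$$

Let $dh$ be the measure on the fibres of $\mathbf n$ obtained from the Lebesgue measures normalized by $\mathbb Z^{\mathcal A}$ and $N$. The subgroup $\Gamma=T(\mathcal O_S)\Pi(E_S^\times)$ is open of finite index in $T(F_S)$. Put
$$c_S=\frac{C_S\,[T(F_S):\Gamma]}{\big(\operatorname{Res}_{s=1}\zeta_F^S(s)\big)^r\prod m_\alpha}.$$

**Proposition 5.2.** *The measures $M_\theta$ are uniformly locally bounded. As $\theta\to\infty$ in $V$, they converge vaguely to the measure*
$$M=c_S\,\mathbf 1_\Gamma(t)\,|\omega|_S\,dh$$
*on the set (5.1).*

*Proof.* Choose representatives $\varepsilon$ for the finite group $T(\mathcal O_S)/\Pi(\mathcal O_{E,S}^\times)$. For an $S$-simple rational point, we can write $t(y)=\Pi(x)\varepsilon$, with $x$ generating its ideal. Here $\varepsilon$ is unique, and $x$ is unique modulo $\Gamma_0=\ker(\Pi|_{\mathcal O_{E,S}^\times})$.

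Put $h(x)=(m_\alpha\log|x_\alpha|_S)_\alpha$. For a test function $\Phi$, the function $(y,x)\mapsto\Phi(y\varepsilon,h(x))$ on $\tilde Y(F_S)$ has compact support modulo $\Gamma_0$, by Dirichlet's unit theorem. It is therefore the $\Gamma_0$-periodization of a compactly supported continuous function $\Phi_\varepsilon$. We obtain
$$M_\theta(\Phi)=\sum_\varepsilon\mu_\theta(\Phi_\varepsilon).$$

Proposition 5.1 gives local boundedness and convergence. The limit is $du$ times a measure on the group
$$\mathfrak T=\{(t,h):t\in\Gamma,\ \mathbf n(h)=\log|t|_S\}.$$
This measure is invariant under $T(\mathcal O_S)$ and under all $(\Pi(x),h(x))$. These generate $\mathfrak T$, since $z_\theta$ gives $(1,\theta)$. So it is a Haar measure.

To normalize it, replace $\mu_\theta$ by $\mu_\theta^{(0)}$. This replaces $M_\theta$ by
$$du\times\sum_{(t,\mathfrak a)}w(\mathfrak a)\,\delta_{(t,\,h(\mathfrak a)-\theta)},$$
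where $t\in T(F)$ has the valuations outside $S$ prescribed by $\mathfrak a$. For each $\mathfrak a$, there is exactly one such $t$ modulo $T(\mathcal O_S)$. Thus the push-forward of the limit from $\mathfrak T/T(\mathcal O_S)$ to $\mathbb R^{\mathcal A}$ is (4.4).

By the class number formula, the norm-one subgroup of $F_S^\times$ modulo $\mathcal O_S^\times$ has volume $\operatorname{Res}_{s=1}\zeta_F^S(s)$. The fibres of $\mathfrak T/T(\mathcal O_S)\to\mathbb R^{\mathcal A}$ therefore have volume $(\operatorname{Res}_{s=1}\zeta_F^S(s))^r/[T(F_S):\Gamma]$. This gives $c_S$. ∎

## 6. Counting simple points

Let $\phi\in C_c(Y(F_S))$ be nonnegative, and let $\eta:Y(F_S)\to\mathbb R$ be continuous. Define
$$N_{\phi,\eta}(B)=\sum_{\substack{y\in Y(F)\ S\text{-simple}\\ \eta(y)+\lambda(h(y))\le\log B}}\phi(y).$$
Such a count at level $S$ is also a count at any level $S'\supset S$: absorb the conditions and heights at $S'\setminus S$ into $\phi$ and $\eta$. We may therefore enlarge $S$ freely.

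**Proposition 6.1.** *If $H^0(X,\mathcal O_X)=F$ and $b=\dim V$, then*
$$\frac{N_{\phi,\eta}(B)}{B(\log B)^{b-1}}\longrightarrow\alpha(X)\,c_S\int_{t\in\Gamma}\phi\,e^{-\eta}|\omega|_S,\qquad\alpha(X)=\frac1{(b-1)!}\int_{V_+}e^{-\lambda(h)}dh.$$

*Proof.* Choose a linear projection $\mathrm{pr}:\mathbb R^{\mathcal A}\to V$ and a nonnegative $f_0\in C_c(V)$ of integral $1$. Put $k(s)=e^s\mathbf 1_{s\le0}$ and
$$\Phi_s(y,h)=\phi(y)e^{-\eta(y)}f_0(\mathrm{pr}\,h)\,k(\eta(y)+\lambda(h)+s).$$
Then
$$N_{\phi,\eta}(B)=B\int_VM_\theta(\Phi_{\lambda(\theta)-\log B})\,d\theta.\tag{6.1}$$

On (5.1), all $\Phi_s$ are supported in a fixed compact set. Hence $M_\theta(\Phi_s)\ll e^s$, and it vanishes unless $s\le O(1)$ and all $\theta_\alpha\ge-O(1)$.

The discontinuities of $\Phi_s$ are $M$-null, since $\lambda|_V\ne0$. Thus $M_\theta(\Phi_s)\to M(\Phi_s)$ as $\theta\to\infty$, for every $s$.

For fixed $s$, the slice $\lambda(\theta)=\log B+s$ of $V_+$ has volume asymptotic to $\alpha(X)(\log B)^{b-1}$. The part of the slice where some $\theta_\alpha$ is bounded, of either sign, has smaller order, because $V$ contains a strictly positive vector. By dominated convergence in $s$, the normalized count (6.1) tends to $\alpha(X)\int M(\Phi_s)\,ds$. This is the stated limit, since $\int k=\int f_0=1$. ∎

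The next result removes the hypothesis on regular functions.

**Proposition 6.2.** *Suppose only that $V$ contains a vector with all coordinates positive. Then $N_{\phi,\eta}(B)$ is either identically zero, or asymptotic to $cB(\log B)^{b'-1}$ with $c>0$ and $b'\ge\dim V$.*

*Proof.* Suppose first that $H^0(X,\mathcal O_X)=F$ and that some point $y$ is counted. Enlarge $S$ so that $y\in Y(\mathcal O_S)$. Then $t(y)\in\Gamma$, and the limit in Proposition 6.1 is positive.

Otherwise, we induct on $\dim X$. A finite-dimensional $G$-module of regular functions gives a nonconstant equivariant morphism $f$ from $X$ to an affine space. The orbit $O=f(Y)$ is open in its closure.

Every $D_\alpha$ dominates $O$. If not, the ideal of global regular functions vanishing on $D_\alpha$ would be nonzero, and so would contain a $G$-eigenvector. This is a multiple of a character $\chi$ with $\langle\chi,\mathbf n_\beta\rangle\ge0$ for all $\beta$ and $\langle\chi,\mathbf n_\alpha\rangle>0$. That contradicts the existence of a strictly positive vector in $V$.

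Enlarge $S$ so that $f$ is defined over $\mathcal O_S$. At the points being counted, $f$ is $S$-integral and bounded at all places of $S$. It therefore takes only finitely many values. It suffices to treat a connected component $X'$ of a fibre $f^{-1}(z)$ that meets $Y(F)$.

Over $O$, the pair consisting of $X$ and its boundary is a homogeneous fibre bundle. So $X'$ is smooth, and its intersection with the boundary is reduced and smooth exactly where the boundary is smooth. The identity component of $G_z$ is split solvable. It acts on $X'$ with dense orbit $Y\cap X'$ and unipotent stabilizer.

Every $D_\alpha$ meets $X'$, since $G_z(\bar F)$ permutes the components of the geometric fibre transitively. Give each component of $D_\alpha\cap X'$ the integer $m_\alpha$. Its cocharacter, viewed in $N$, is $\mathbf n_\alpha$. Hence the space $V'$ for $X'$ contains a strictly positive vector, and $\dim V'\ge\dim V$.

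After enlarging $S$, simplicity for $X$ and for $X'$ agree on $Y\cap X'$. By adjunction, the pole orders of their invariant forms agree up to the divisor of a character. By the product formula, this character only changes $\eta$. The points on $X'$ are thus counted by a function of the same form, and induction applies. ∎

## 7. Proofs of the main theorems

Now let $X$ be projective, as in §1. We use the notation $d_\beta,\mathbf n_\beta$ for all $\beta\in\overline{\mathcal A}$.

By Borel's fixed point theorem, every nonempty complete linear system contains a $G$-stable divisor. The effective cone is therefore generated by the $D_\beta$. Lemma 4.1 shows that $-(K_X+\Delta)$ is big, so $a$ is a positive rational number. Replacing $L$ by the $\mathbb Q$-line bundle $aL$, we may assume $a=1$.

Let $\mathcal A$ index the divisors outside the minimal face containing $L+K_X+\Delta$. Then
$$L+K_X+\Delta\sim_{\mathbb Q}\sum_{\beta\notin\mathcal A}e_\beta D_\beta,\qquad e_\beta>0.$$
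Put $e_\alpha=0$ for $\alpha\in\mathcal A$. We apply §§4–6 to
$$X^\circ=X\setminus\bigcup_{\beta\notin\mathcal A}D_\beta.$$
Its space $V$ is the annihilator of the minimal face, so $\dim V=b$. A supporting functional of that face gives a strictly positive vector in $V$.

Factor $\mathrm{Ht}_L=\prod_v\mathrm{Ht}_v$ on $Y$ using the representative
$$L\sim_{\mathbb Q}\sum_\beta(d_\beta-1+1/m_\beta+e_\beta)D_\beta.$$
Each measure $\tau_v=\mathrm{Ht}_v^{-1}|\omega|_v$ is finite, because $\Delta$ has normal crossings and coefficients less than $1$.

Fix a large $S_1\supset S_0$ outside which all the data have good reduction and the metrics come from the model. At $v\notin S_1$, simple points are Campana, and $\mathrm{Ht}_v^{-1}=W_v$ on them. Moreover, for some $\delta>0$,
$$\tau_v\{\text{Campana points that are not simple}\}\ll q_v^{-1-\delta}.\tag{7.1}$$

To see this, note that the Campana points in any residue disc have mass $O(q_v^{-n})$, since $\sum_{j\ge m}q_v^{-j/m}\ll q_v^{-1}$. There are three ways to fail to be simple.

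- The point reduces to a singular point of the boundary. There are $O(q_v^{n-2})$ such discs.
- It reduces to $D_\beta$ with $\beta\notin\mathcal A$. There are $O(q_v^{n-1})$ such discs, and we gain a factor $q_v^{-e_\beta}$.
- Its multiplicity along some $D_\alpha$ exceeds $m_\alpha$. There are $O(q_v^{n-1})$ relevant discs, and we gain a factor $q_v^{-1/m_\alpha}$.

Let $N(B)$ denote the counting function in Theorem 1.1.

**Lemma 7.1.** *For $B\ge2$, we have $N(B)\ll B(\log B)^{b-1}$. For every $\epsilon>0$, there are $S\supset S_1$ and a compact set $C\subset Y(F_S)$ such that all but at most $\epsilon B(\log B)^{b-1}$ of the points counted are $S$-simple and lie in $C$.*

*Proof.* Give $Y(\mathbb A)$ the measure
$$\mathrm{vol}=|\omega|_{S_1}\prod_{v\notin S_1}(1-q_v^{-1})^{-r}|\omega|_v.$$
Let $\mathcal N$ be a compact neighbourhood of $1$ in $G(\mathbb A)$, with components $G(\mathcal O_v)$ outside $S_1$. For any $\mathcal Y\subset Y(F)$, unfolding with the corresponding right Haar measure gives
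$$\#\mathcal Y\ll\int_{G(F)\backslash G(\mathbb A)}\sum_{y\in Y(F)}\mathbf 1_{\mathcal Y\mathcal N}(yg)\,dg=\mathrm{vol}(\mathcal Y\mathcal N).\tag{7.2}$$

Choose local Weil functions $h_{\beta,v}\ge0$ for the $D_\beta$, given by the model outside $S_1$. Put $\bar h=(\sum_vh_{\beta,v})_\beta$. Translation by $\mathcal N$ changes $h_{\beta,v}$ by $O(1)$ for $v\in S_1$. At other places it preserves these functions and simplicity.

Since $L$ is big, it is represented by a boundary divisor with all coefficients positive. Let $\lambda^+$ be the corresponding linear form. On $Y(F)\mathcal N$, the product formula gives
$$\mathbf n(\bar h)=O(1),\qquad\log\mathrm{Ht}_L=\lambda^+(\bar h)+O(1).\tag{7.3}$$

For an adelic point, let $\Sigma$ be the union of $S_1$ and the finite set of places where it is not simple. Fix $\Sigma$ and the coordinates $y_\Sigma$. The other coordinates determine an ideal $\mathfrak a$. Those with a given $\mathfrak a$ have mass $w(\mathfrak a)$ for the corresponding factors of $\mathrm{Ht}_L^{-1}\mathrm{vol}$.

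If $\mathrm{Ht}_L\asymp Be^{-j}$, then (7.3) confines $h(\mathfrak a)$ to a bounded neighbourhood of an affine space of dimension $b-1$, inside a cube of side $O(\log B)$. By (4.3), these ideals have total weight $O((\log B)^{b-1})$, uniformly in $y_\Sigma$. Multiplying by $Be^{-j}$ and summing over $j\ge-O(1)$ gives $O(B(\log B)^{b-1})$.

It remains to integrate over $(\Sigma,y_\Sigma)$, imposing the Campana conditions outside $S_1$. By (7.1), these data have finite total mass. Together with (7.2), this proves the first assertion.

The mass of the data with $\Sigma\not\subset S$ tends to zero as $S$ grows. For fixed $S$, the mass of the data with some $h_{\beta,v}>R$, for $v\in\Sigma$, tends to zero as $R\to\infty$. Apply (7.2) to the exceptional points, with $C=\{h_{\beta,v}\le R\text{ for all }\beta\text{ and }v\in S\}$ and $R$ large. This proves the second assertion. ∎

*Proof of Theorem 1.1.* Given $\epsilon>0$, take $S$ and $C$ as in Lemma 7.1. We may arrange that a fixed Campana point is $S$-simple and lies in $C$.

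Choose a compactly supported continuous function with values in $[0,1]$ that equals $1$ on $C$. Let $\phi$ be its product with the locally constant indicator of the Campana conditions at $S\setminus S_0$. Put $\eta=\sum_{v\in S}\log\mathrm{Ht}_v$. Then
$$N_{\phi,\eta}(B)\le N(B)\le N_{\phi,\eta}(B)+\epsilon B(\log B)^{b-1}.$$

By Proposition 6.2, $N_{\phi,\eta}(B)\sim c_\epsilon B(\log B)^{b'-1}$ with $c_\epsilon>0$ and $b'\ge b$. The upper bound in Lemma 7.1 forces $b'=b$. So the lower and upper limits of $N(B)/(B(\log B)^{b-1})$ both lie in $[c_\epsilon,c_\epsilon+\epsilon]$. Since $\epsilon$ is arbitrary, the limit exists and is positive. ∎

*Proof of Theorem 1.2.* Here $X^\circ=X$, all $m_\alpha$ equal $1$, and $\tau_v$ is Peyre's local measure.

Let $\mathbf c\in N$ and $y_0\in Y(F)$. The curve $s\mapsto y_0\mathbf c(s)$ extends to $s=0$. It is defined over $F$, so it meets all geometric components of $D_\alpha$ at $s=0$ with the same multiplicity $a_\alpha$. Therefore
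$$\mathbf c=\sum_\alpha a_\alpha[F_\alpha:F]\,\mathbf n_\alpha.$$
It follows that $\Pi$ has a section, so $\Gamma=T(F_S)$. It also follows that $\mathbf n:\mathbb Z^{\mathcal A}\to N$ is surjective.

Thus $V=\operatorname{Pic}(X)^\vee_{\mathbb R}$ carries the measure normalized by the dual lattice, and $V_+$ is dual to the effective cone. So $\alpha(X)$ is Peyre's effective cone constant.

The presentation of $\operatorname{Pic}X_{\bar F}$ by boundary divisors gives
$$L(s,\operatorname{Pic}X_{\bar F})=\zeta_F(s)^{-r}\prod_\alpha\zeta_{F_\alpha}(s).$$
By (4.1), we can therefore rewrite $c_S$ as
$$c_S=\lim_{s\to1}(s-1)^bL^S(s,\operatorname{Pic}X_{\bar F})\prod_{v\notin S}\frac{\tau_v\{\text{simple points}\}}{L_v(1,\operatorname{Pic}X_{\bar F})}.$$

Apply Proposition 6.1 and Lemma 7.1, letting the cutoffs $\phi$ increase to $1$ and $S$ increase. By (7.1), we obtain $c=\alpha(X)\tau(X(\mathbb A))$, where $\tau$ is the Tamagawa measure. Since $X$ is $F$-rational, $H^1(F,\operatorname{Pic}X_{\bar F})=0$ and $\operatorname{Br}X=\operatorname{Br}F$. Hence this is Peyre's constant.

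Finally, multiply $\phi$ by any nonnegative continuous function on $X(\mathbb A)$ that depends on finitely many places. The same argument gives its integral against $\tau$ in place of $\tau(X(\mathbb A))$. Such functions span a dense subspace of $C(X(\mathbb A))$, which proves equidistribution. ∎
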